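# Inverse scattering for the continuum Calogero–Moser equation in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank and Read developed the direct scattering theory of the continuum Calogero–Moser equation and left the inverse problem open. We solve it for all potentials in $L^2(\mathbb R)$, with no decay, smallness or Hardy-space assumption, and with embedded eigenvalues allowed. Once the phase space is completed by point particles, the scattering transform is a bijection of this space, and up to a conjugate reflection it is its own inverse. This gives uniqueness, a reconstruction formula and the exact range. It also proves that the data proposed by Frank and Read are complete. As applications we obtain large-data local well-posedness in $L^2(\mathbb R)$, and global well-posedness and scattering below the sharp mass threshold $2\pi$.

## 1. Introduction

Write $L^2=L^2(\mathbb R)$, $D=-i\partial_x$, $C_+=1_{(0,\infty)}(D)$ and $L^2_+=C_+L^2$. The Fourier transform $\mathcal Ff=\hat f$ is unitary, inner products are linear in the first argument, and $vv^*f=\langle f,v\rangle v$. The equation
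$$i\partial_tq=-\partial_x^2q+2iq\,C_+\partial_x|q|^2\tag{CM}$$
has the Lax operator $L_q=D-qC_+\bar q$. For $q\in L^2$ we let it act in the whole of $L^2$, on the domain
$$\mathcal D_q=\{h\in L^2\cap L^\infty:\ Dh-qC_+(\bar qh)\in L^2\}.$$

### 1.1. Known results

For $q\in L^2_+$, Gérard and Lenzmann [GL] showed that $L_q$ has finitely many eigenvalues $\lambda_1,\dots,\lambda_N$, all simple. Frank and Read [FR] excluded singular continuous spectrum, constructed a distorted Fourier transform and a scattering coefficient $\beta$, and proved
$$\|q\|_2^2=\tfrac1{2\pi}\|\beta\|_2^2+2\pi N.$$
For $q\in L^1\cap L^2_+$ they defined constants $\gamma_j$ and proposed that $(\beta,\lambda_j,\gamma_j)$ is a complete set of spectral data.

The direct theory is continued in [D1, D2]. Tian and Zhang [TZ] use it to study soliton resolution, and record that the inverse theory remains open. On the torus, Badreddine [B] constructed Birkhoff coordinates for the defocusing equation. I know of no earlier uniqueness or range theorem for general potentials on the line.

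For the Cauchy problem, Killip, Laurens and Vişan [KLV] proved global well-posedness in $L^2_+$ for $\|q\|_2^2<2\pi$. Larger masses in $L^2_+$ are treated in [TZ]. Outside the Hardy space, local well-posedness is known in subcritical Sobolev spaces [MP, CFL], and Hadama [H] proved well-posedness and scattering in $L^2$ for small mass. For scattering in $L^2_+$ see [C] (defocusing), [KLMV] (small mass) and [TZ] (additional spectral hypotheses).

### 1.2. The completed phase space

A **triple** $(X,L,v)$ consists of self-adjoint operators $X,L$ and a vector $v$ in a Hilbert space, such that $(X-z)^{-1}$ preserves $\operatorname{dom}L$ for all nonreal $z$, and
$$\langle Lf,Xg\rangle-\langle Xf,Lg\rangle=i\langle Bf,g\rangle,\qquad B:=1-vv^*,\tag{1.1}$$
for all $f,g\in\operatorname{dom}X\cap\operatorname{dom}L$.

For a finite set $E\subset\mathbb R$ let $\mathcal H_E=L^2\oplus\mathbb C^E$, with standard basis $(\delta_a)_{a\in E}$ in $\mathbb C^E$. Let $X$ act as multiplication by $x$ on $L^2$ and by $X\delta_a=a\delta_a$. Let $Q$ be the projection onto $L^2$.

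A **configuration** $\mathbf q=(q,E,L)$ consists of $q\in L^2$, a finite set $E$, and an operator $L$ in $\mathcal H_E$ such that:

- $(X,L,v_{\mathbf q})$ is a triple, where $v_{\mathbf q}=q/\sqrt{2\pi}+\sum_a\delta_a$;
- $\operatorname{dom}L\cap L^2=\mathcal D_q$, and $QLh=L_qh$ for $h\in\mathcal D_q$.

Let $\mathfrak M$ be the set of configurations. We identify $q\in L^2$ with $(q,\emptyset,L_q)$. The points of $E$ should be thought of as particles of mass $2\pi$.

Finally, let $Jf(x)=\overline{f(-x)}$, an antiunitary map $\mathcal H_E\to\mathcal H_{-E}$, and put $\mathcal J(q,E,L)=(Jq,-E,JLJ^{-1})$. Since $J$ commutes with $D$ and $C_+$ and anticommutes with $X$, the map $\mathcal J$ is an involution of $\mathfrak M$.

### 1.3. New results

**Theorem A.**

1. *For every $q\in L^2$ and every finite $E$, the configurations $(q,E,L)$ are in explicit bijection with the parameters $(\kappa_a,\rho_a)_{a\in E}\in(\mathbb C\times\mathbb R)^E$.*

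2. *Let $\mathbf q=(q,E,L)\in\mathfrak M$. Then $L$ has no singular continuous spectrum. Its eigenvalues form a finite set $\Lambda$ and are simple, with unit eigenvectors $\varphi_\lambda=1_{\{\lambda\}}(L)v_{\mathbf q}$. The strong limits*
$$W^\pm_{\mathbf q}=\lim_{t\to\pm\infty}e^{itL}e^{-itD}$$
*exist and are isometries of $L^2$ onto $\mathcal H_{ac}(L)$. Define*
$$\Phi_{\mathbf q}f=\mathcal F(W^+_{\mathbf q})^*f\oplus(\langle f,\varphi_\lambda\rangle)_{\lambda\in\Lambda},\qquad b=\sqrt{2\pi}\,\mathcal F(W^+_{\mathbf q})^*v_{\mathbf q},\qquad M=-\Phi_{\mathbf q}X\Phi_{\mathbf q}^*.$$
*Then the **scattering data** $\mathcal S\mathbf q:=(b,\Lambda,M)$ again form a configuration, and*
$$\|q\|_2^2+2\pi|E|=\|b\|_2^2+2\pi|\Lambda|.$$

3. *The map $\mathcal S:\mathfrak M\to\mathfrak M$ is a bijection, and $\mathcal S^{-1}=\mathcal J\mathcal S\mathcal J$. If $\mathcal S\mathbf q=\mathbf b=(b,\Lambda,M)$, then*
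$$E=-\sigma_p(M),\qquad \hat q=\sqrt{2\pi}\,(W^-_{\mathbf b})^*v_{\mathbf b}.\tag{1.2}$$

Thus the scattering data are a function $b\in L^2$, the eigenvalues, and three real numbers for each eigenvalue. These three numbers are already visible for the solitons $e^{i\theta}\sqrt{2y}/(x-x_0+iy)$, $y>0$, all of which have $b=0$ and $\Lambda=\{0\}$.

**Theorem B.**

1. *$\mathcal S$ is injective on $L^2$. A configuration $(b,\Lambda,M)$ lies in $\mathcal S(L^2)$ if and only if $M$ has no eigenvalue.*

2. *The set $\mathcal U=\{q\in L^2:\sigma_p(L_q)=\emptyset\}$ is open and contains the ball $\{\|q\|_2^2<2\pi\}$. The map $q\mapsto b$ is a norm-preserving homeomorphism of $\mathcal U$ onto itself.*

3. *Let $q\in L^2$. Then $q\in L^2_+$ if and only if $b=0$ on $(-\infty,0)$ and $Mh=Dh$ for all $h\in C_c^\infty(-\infty,0)$. Given the first condition, the second only prescribes $\kappa_\lambda$ for the negative $\lambda\in\Lambda$. For $q\in L^2_+$ the Frank–Read coefficient is $\beta=\sqrt{2\pi}\,i\,b$.*

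4. *Two potentials in $L^1\cap L^2_+$ with the same Frank–Read data $(\beta,\lambda_j,\gamma_j)$ are equal.*

To describe the dynamics, write $\lambda$ for the position operator on the spectral side and put $Z_t=e^{-it\lambda^2}\oplus1$. Define
$$\mathcal E_t(b,\Lambda,M)=\big(e^{-it\lambda^2}b,\ \Lambda,\ Z_t\overline{(M-2t\lambda)}Z_t^*\big),\qquad\Psi_t=\mathcal S^{-1}\mathcal E_t\mathcal S,$$
where the bar denotes operator closure. Let $\Omega=\{(t,q)\in\mathbb R\times L^2:\Psi_tq\in L^2\}$, and let $I(q)$ be the component of $\{t:(t,q)\in\Omega\}$ containing $0$.

**Theorem C.**

1. *$\Psi_t$ is a one-parameter group on $\mathfrak M$. We have $(t,q)\in\Omega$ if and only if $\overline{x+2tL_q}$ has no eigenvalue. The set $\Omega$ is open, and $(t,q)\mapsto\Psi_tq$ is continuous from $\Omega$ to $L^2$.*

2. *For $q_0\in H^\infty(\mathbb R)$, the maximal solution of (CM) is $\Psi_tq_0$, $t\in I(q_0)$. Hence (CM) is locally well posed in $L^2$ for arbitrary mass, in the sense that the smooth flow has a unique continuous extension.*

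3. *If $q_0\in L^2$ and $\Psi_{t_*}q_0=(q_*,E,L)$, then $|\Psi_tq_0|^2dx$ converges weakly to $|q_*|^2dx+2\pi\sum_{a\in E}\delta(x-a)$ as $t\to t_*$ with $(t,q_0)\in\Omega$.*

4. *If $\|q_0\|_2^2<2\pi$, then $I(q_0)=\mathbb R$. For every $q_0\in\mathcal U$ we have $\Psi_tq_0\in L^2$ for all large $t$, and*
$$\|\Psi_tq_0-e^{it\partial_x^2}\mathcal F^{-1}\mathcal Sq_0\|_2\to0\qquad(t\to+\infty).$$

The threshold $2\pi$ is sharp: for $q_0=e^{-ix^2/4}\sqrt2/(x+i)$, the operator $\overline{x+2L_{q_0}}$ has an eigenvalue. Quantization of the concentrated mass at blow-up was known under further hypotheses, together with finer information on the profile [KK, TZ].

Formula (1.2) takes the place of the Riemann–Hilbert problem suggested in [FR], which is not studied here.

**Sources of the ideas.** The commutator (1.1) and the operator $x+2tL_q$ come from [G, GL, KLV]. Under additional hypotheses, [TZ] identifies the compression of the Hardy-space position operator to the continuous subspace with a scalar model built from $\beta$. Theorem A is a continuum version of the self-duality of the rational Calogero–Moser system [R, W].

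## 2. Triples

Throughout, $v_\sigma=e^{i\sigma X}v$ and $R(k)=(L-k)^{-1}$.

**Lemma 2.1.** *For self-adjoint $X,L$ and a vector $v$, the following are equivalent.*

(a) *$(X,L,v)$ is a triple.*

(b) *For all nonreal $z$, $G=(X-z)^{-1}$ preserves $\operatorname{dom}L$, and $LG-GL=iGBG$.*

(c) *For all real $s$,*
$$L_s:=e^{isX}Le^{-isX}+s=L+\int_0^sv_\sigma v_\sigma^*\,d\sigma.\tag{2.1}$$

(d) *For all nonreal $k$, $R=R(k)$ preserves $\operatorname{dom}X$, and $XR-RX=-iRBR$.*

*In particular, $(X,L,v)$ is a triple if and only if its **dual** $(L,-X,v)$ is.*

*Proof.* Applying (1.1) to $Gf$ and $G^*g$, with $f,g\in\operatorname{dom}L$, gives (a)⇒(b).

Condition (c) is equivalent to
$$\langle e^{-isX}f,Lg\rangle-\langle e^{-isX}Lf,g\rangle=-\int_0^s\langle e^{-i(s-\sigma)X}Be^{-i\sigma X}f,g\rangle\,d\sigma\qquad(f,g\in\operatorname{dom}L).$$
The Laplace transforms of this identity over $s>0$ and $s<0$ are the weak form of (b). Hence (b)⇔(c).

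Under (c), $e^{isX}Re^{-isX}=(L_s-s-k)^{-1}$ has derivative $RBR$ at $s=0$. This gives (d). Condition (d) is (b) for the dual, so applying (b)⇒(d) to the dual gives (d)⇒(b).

It remains to derive (1.1) from (d). Put $N_\varepsilon=(1+i\varepsilon L)^{-1}$. By (d), $[X,N_\varepsilon]=\varepsilon N_\varepsilon BN_\varepsilon$. Since $LN_\varepsilon=(1-N_\varepsilon)/(i\varepsilon)$, for $f,g\in\operatorname{dom}X$ and real $a$ we obtain
$$\langle LN_\varepsilon f,(X-a)g\rangle-\langle LN_\varepsilon(X-a)f,g\rangle=i\langle N_\varepsilon BN_\varepsilon f,g\rangle.\tag{2.2}$$
If also $f,g\in\operatorname{dom}L$, let $\varepsilon\to0$. ∎

**Lemma 2.2.** *Let $(X,L,v)$ be a triple.*

(a) *If $a\in\mathbb R$, $f,g\in\operatorname{dom}X$ and $(X-a)f,(X-a)g\in\operatorname{dom}L$, then*
$$\langle f,L(X-a)g\rangle-\langle L(X-a)f,g\rangle=i\langle Bf,g\rangle.\tag{2.3}$$

(b) *Every eigenvalue $a$ of $X$ is simple, and $\|1_{\{a\}}(X)v\|=1$. So there are at most $\|v\|^2$ eigenvalues.*

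(c) *Let $(X_n,L_n,v_n)$ be triples with $v_n\to v$ and $X_n\to X$ in the strong resolvent sense. If $X$ has no eigenvalue, then neither does $X_n$ for large $n$.*

(d) *For real $c$, the operator $X+cL$ is essentially self-adjoint on $\operatorname{dom}X\cap\operatorname{dom}L$. The space $R(i)\operatorname{dom}X$ is a core, and $(\overline{X+cL},L,v)$ is a triple.*

*Proof.* (a) Let $\varepsilon\to0$ in (2.2).

(b) For $P_a=1_{\{a\}}(X)$, part (a) gives $P_aBP_a=0$, that is, $P_a=(P_av)(P_av)^*$.

(c) The spectral measures of $(X_n,v_n)$ converge weakly, and are tight. If infinitely many had an atom of mass $1$, the limit would have an atom. Now use (b).

(d) Let $g=(X+cL)^*f$. Testing against $N_\varepsilon^*h$ with $h\in\operatorname{dom}X$ shows that $N_\varepsilon f\in\operatorname{dom}X$ and
$$(X+cL)N_\varepsilon f=N_\varepsilon g+\varepsilon N_\varepsilon BN_\varepsilon f\to g.$$
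This proves essential self-adjointness. If $f\in\operatorname{dom}X\cap\operatorname{dom}L$, then $N_\varepsilon f\in R(i)\operatorname{dom}X$, which proves the core property. Condition (d) of Lemma 2.1 passes to the closure. ∎

The next lemma recovers a free momentum operator from any triple. For operators, $\|\cdot\|_1$ is the trace norm.

**Lemma 2.3.** *The norm limit $T=T(X,L,v)=\lim_{s\to+\infty}(L_s-i)^{-1}$ exists, and*
$$\|(L_s-i)^{-1}-T\|_1\le\big\langle\big(\tfrac\pi2-\arctan(L+s)\big)v,v\big\rangle.\tag{2.4}$$

*Proof.* By (2.1), the derivative of $(L_s-i)^{-1}$ is $-(L_s-i)^{-1}v_sv_s^*(L_s-i)^{-1}$. This rank-one operator has trace norm $\|(L+s-i)^{-1}v\|^2$. Integrate in $s$ and use the spectral theorem. ∎

Let $P$ be the finite-rank projection onto the span of the eigenvectors of $X$, and let $Q=1-P$. Let $L^c=QL$ on $\operatorname{dom}L\cap\operatorname{ran}Q$. Self-adjointness of such compressions is due to Stenger [S].

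**Lemma 2.4.** *$(X|_{\operatorname{ran}Q},L^c,Qv)$ is a triple. Its limit operator $T^c$ satisfies $T=T^c\oplus0$. Moreover, $\operatorname{dom}L=\operatorname{dom}L^c\dotplus R(i)\operatorname{ran}P$, and $P$ maps the second summand bijectively onto $\operatorname{ran}P$.*

*Proof.* For nonreal $k$, the matrix $F(k)=PR(k)P$ has definite imaginary part on $\operatorname{ran}P$, so it is invertible there. The operator
$$R^c(k)=R(k)-R(k)PF(k)^{-1}PR(k)$$
maps into $\operatorname{dom}L^c$, vanishes on $\operatorname{ran}P$, and satisfies $Q(L-k)R^c(k)=Q$. Thus the symmetric operator $L^c$ is self-adjoint, with resolvent $R^c(k)$. The triple property is inherited, and the decomposition of the domain follows from the invertibility of $F(i)$.

For $k=i-s$ we have $\|R(k)P\|^2=\|PR(k)\|^2=\|\operatorname{Im}F(k)\|$. Hence
$$\|R(k)-R^c(k)\|\le\|F(k)^{-1}\|\,\|\operatorname{Im}F(k)\|.$$
Since $(L_s-i)^{-1}=e^{isX}R(i-s)e^{-isX}$, it suffices to find $s_n\to\infty$ with $s_nF(i-s_n)\to1$.

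The entries of $F(i-s)$ are $\int(\lambda+s-i)^{-1}d\nu_{jl}(\lambda)$, with finite complex measures satisfying $\nu_{jl}(\mathbb R)=\delta_{jl}$. Given a small $\varepsilon>0$, choose $A$ so that $|\nu_{jl}|(\{|\lambda|>A\})<\varepsilon^2$. The contribution of $[-A,A]$, multiplied by $s$, tends to $\delta_{jl}+O(\varepsilon^2)$. By Kolmogorov's weak-type $(1,1)$ inequality for the Hilbert transform, the remaining contribution exceeds $\varepsilon/S$ in modulus only on a set of $s$ of measure at most $C\varepsilon S$. So for large $S$ some $s\in[S,2S]$ satisfies $sF(i-s)=1+O(\varepsilon)$. ∎

Write $\mu_h$ for the spectral measure of $h$ with respect to $X$. The following is an abstract Sobolev inequality.

**Lemma 2.5.** *If $X$ has no eigenvalue, then for $h\in\operatorname{dom}L$ the measure $\mu_h$ has a bounded density, and*
$$\|d\mu_h/dx\|_\infty\le C\big(\|h\|\|Lh\|+\|h\|^2\big),\tag{2.5}$$
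*where $C$ depends only on $\mu_v$. Consequently, in any triple, $X$ and $L$ have no singular continuous spectrum.*

*Proof.* Put $\nu(A)=\langle1_A(X)h,v\rangle$. For $\theta(x)=(x-z)^{-1}$, Lemma 2.1(b) says
$$\int\theta'\,d\mu_h=i\langle\theta(X)h,Lh\rangle-i\langle\theta(X)Lh,h\rangle+\iint\frac{\theta(x)-\theta(y)}{x-y}\,d\nu(x)\,d\bar\nu(y).$$
Fix $a\in\mathbb R$ and $\eta>0$. By linearity and dominated convergence, the identity also holds for
$$\theta(x)=\arctan\frac{x-a}\eta=\int_\eta^\infty\operatorname{Re}\frac1{x-a-it}\,dt.$$
With $r(x)=\eta+|x-a|$, this function satisfies
$$0\le\frac{\theta(x)-\theta(y)}{x-y}\le\frac{C_0}{r(x)+r(y)}$$
for an absolute constant $C_0$. To see this, suppose $r(x)\ge r(y)$. Use $|\theta|\le\pi/2$ if $|x-y|\ge r(x)/2$, and $\theta'\le2/r$ otherwise.

Let
$$Y(\eta)=\sup_{t\ge\eta}t^{-1}\mu_h([a-t,a+t])<\infty.$$
Then $\mu_h\{r\le t\}\le Y(\eta)t$ for all $t>0$, so
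$$\int\frac{r(y)^{-1/2}}{r(x)+r(y)}\,d\mu_h(y)\le Y(\eta)\int_0^\infty\frac{t^{-1/2}\,dt}{r(x)+t}=\pi Y(\eta)\,r(x)^{-1/2}.$$
By Schur's test, the kernel $(r(x)+r(y))^{-1}$ has norm at most $\pi Y(\eta)$ on $L^2(\mu_h)$. Projecting $v$ onto the cyclic subspace of $h$ shows that $|\nu|=g\,\mu_h$ with $g^2\mu_h\le\mu_v$.

Since $\mu_v$ has no atoms, we can choose $\varrho>0$ such that $C_0\pi\mu_v([a-\varrho,a+\varrho])\le\frac14$ for all $a$. Splitting the double integral into $[a-\varrho,a+\varrho]^2$ and its complement gives
$$\frac{\mu_h([a-\eta,a+\eta])}{2\eta}\le\pi\|h\|\|Lh\|+\frac14Y(\eta)+\frac{C_0}\varrho\|h\|^2\|v\|^2.$$
Take the supremum over $\eta\ge\eta_0$, absorb $\frac14Y(\eta_0)$, and let $\eta_0\to0$. This proves (2.5).

As $\operatorname{dom}L$ is dense, $X$ is absolutely continuous. The last assertion follows from Lemma 2.4 and duality. ∎

## 3. The structure of configurations

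**Lemma 3.1.** *Let $q\in L^2$.*

(a) *$L_q$ is self-adjoint. With its graph norm, $\mathcal D_q$ embeds continuously in the bounded continuous functions.*

(b) *The map $q\mapsto(L_q-i)^{-1}-(D-i)^{-1}$ is continuous from $L^2$ to the trace class.*

(c) *$(x,L_q,q/\sqrt{2\pi})$ is a triple, with $T=(D-i)^{-1}$.*

(d) *For every $a\in\mathbb R$, some $h\in\mathcal D_q$ has $h(a)\ne0$.*

*Proof.* Elements of $\mathcal D_q$ have derivative in $L^1+L^2$. They are therefore continuous, and integration by parts shows that $L_q$ is symmetric.

The kernel of $R_0=(D-k)^{-1}$ is bounded by $e^{-|\operatorname{Im}k||x-y|}$. Hence $R_0$ maps $L^1+L^2$ boundedly into $L^2\cap L^\infty$. The operators $\bar qR_0$, $R_0q$ and $\bar qR_0q$ are Hilbert–Schmidt and depend continuously on $q$. The last has norm less than $\frac12$ if $k=\pm i\tau$ with $\tau$ large. For these $k$,
$$R_0+R_0qC_+\,(1-C_+\bar qR_0qC_+)^{-1}\,C_+\bar qR_0\tag{3.1}$$
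is a right inverse of $L_q-k$, bounded from $L^2$ to $L^2\cap L^\infty$. This proves (a) and, with the resolvent identity, (b).

Put $C_s=1_{(s,\infty)}(D)$. Then $e^{isx}L_qe^{-isx}+s=D-qC_s\bar q$. Since $C_+-C_s$ has kernel $\frac1{2\pi}\int_0^se^{i\sigma(x-y)}d\sigma$, identity (2.1) holds.

The resolvent of $D-qC_s\bar q$ is (3.1) with $C_s$ in place of $C_+$, and $C_s\to0$ strongly as $s\to+\infty$. So this resolvent applied to $g\in L^2$ lies in $\mathcal D_q$ and tends to $R_0g$ in $L^2\cap L^\infty$. This gives (c) and (d). ∎

The next statement is a Stone–von Neumann theorem for triples.

**Proposition 3.2.** *Let $(X,L,v)$ be a triple. Suppose that $V$ is an isometry of $L^2$ onto $\mathcal H_{ac}(X)$ with*
$$e^{isX}V=Ve^{isx},\qquad TV=V(D-i)^{-1}.$$
*Then $V^*L^cV=L_q$, where $q=\sqrt{2\pi}\,V^*v$.*

*Proof.* By Lemmas 2.4 and 2.5 we may assume that $V=1$, $X=x$, $L=L^c$ and $T=(D-i)^{-1}$.

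Let $f\in H^1$, $g=(D-i)f$ and $f_s=(L_s-i)^{-1}g$. Then $f_s\to f$ in $L^2$. Each $(X,L_s,v_s)$ is a triple with $\mu_{v_s}=\mu_v$, so (2.5) bounds $f_s$ uniformly in $L^\infty$. Hence $\bar qf_s\to\bar qf$ in $L^2$.

Let $h\in\operatorname{dom}L$. By (2.5), $h$ is bounded. By (2.1),
$$\langle g,h\rangle=\langle f_s,(L+i)h\rangle+\langle1_{(0,s)}(D)\bar qf_s,\bar qh\rangle.$$
Letting $s\to\infty$ gives $\langle Df,h\rangle=\langle f,Lh\rangle+\langle\bar qf,C_+\bar qh\rangle$ for all $f\in H^1$. Thus $L\subset L_q$. Both operators are self-adjoint, so they are equal. ∎

To describe the particles we need a Hardy inequality on $\mathcal D_q$.

**Lemma 3.3.** *If $h\in\mathcal D_q$ and $h(a)=0$, then $\|h/(x-a)\|_2\le C_{q,a}\|(L_q+i)h\|_2$.*

*Proof.* By the closed graph theorem it suffices to show that $h/(x-a)\in L^2$. Take $a=0$, $I=(-\varrho,\varrho)$ and $q_0=q1_I$. For functions on $I$ put
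$$\|f\|_Y=\|f/x\|_2+\sup_I|x|^{-1/2}|f(x)|,\qquad Kf(x)=i\int_0^xq_0\,C_+(\bar q_0f).$$
On $I$ we have $h=h_0+Kh$, where
$$h_0(x)=i\int_0^x\big(L_qh+qC_+(1_{I^c}\bar qh)\big).$$
The function $h_0$ is bounded, and its derivative is square integrable near $0$. So $\|h_0\|_Y<\infty$ by the usual Hardy inequality. Clearly $\|K\|_{L^\infty\to L^\infty}\le\|q_0\|_2^2$.

Split $\bar q_0f$ at $|y|=2r$. Using the $L^2$ bound for $C_+$ on the inner part and its kernel on the outer part, we get
$$\|C_+(\bar q_0f)\|_{L^2(-r,r)}\le Cr^{1/2}\|q_0\|_2\|f\|_Y.$$
With $\alpha(r)=\|q_0\|_{L^2(r/2<|y|<r)}$, it follows that
$$|x|^{-1/2}|Kf(x)|\le C\|q_0\|_2\|f\|_Y\sum_{n\ge0}2^{-n/2}\alpha(2^{-n}|x|).$$
The norms of $\alpha$ in $L^\infty$ and in $L^2(dr/r)$ are at most $\|q_0\|_2$. Thus $\|Kf\|_Y\le C\|q_0\|_2^2\|f\|_Y$. For small $\varrho$, $K$ is a contraction in both norms. Therefore $h=\sum_nK^nh_0$ and $\|h\|_Y<\infty$. ∎

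### Proof of Theorem A(1)

Fix $q$ and $E$, and put $u=q/\sqrt{2\pi}$ and $v=u+\sum_a\delta_a$. For $a\in E$, let $\chi_a\in\mathcal D_q$ be the element of least graph norm with $\chi_a(a)=1$. Given $\kappa_a\in\mathbb C$, define a bounded functional on $\mathcal D_q$ by
$$\ell_a(h)=\kappa_ah(a)+i\Big\langle\frac{h-h(a)\chi_a}{x-a},u\Big\rangle.\tag{3.2}$$
Define $w_a\in L^2$ by $\ell_a(h)=-\langle(L_q+i)h,w_a\rangle$, and put $e_a=w_a+\delta_a$.

For a Hermitian matrix $(\rho_{ac})_{a,c\in E}$, define $L$ on $\mathcal D_q\dotplus\operatorname{span}\{e_a\}$ by
$$\begin{aligned}\langle Lh,f\rangle&=\langle L_qh,f\rangle,&\langle Lh,e_a\rangle&=-i\langle h,w_a\rangle,\\ \langle Le_a,f\rangle&=i\langle w_a,f\rangle,&\langle Le_a,e_c\rangle&=\rho_{ac},\end{aligned}\tag{3.3}$$
for $h\in\mathcal D_q$ and $f\in L^2$. This operator is self-adjoint. Indeed, it equals $S^*AS$, where $S$ is the bounded invertible map that fixes $L^2$ and sends $e_a$ to $\delta_a$, and $A$ is a bounded symmetric perturbation of $L_q\oplus0$.

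Also $\langle Lh,\delta_a\rangle=\ell_a(h)$. So the parameters are recovered from $L$ by
$$\kappa_a=\langle L\chi_a,\delta_a\rangle,\qquad\rho_a:=\rho_{aa}=\langle Le_a,e_a\rangle.\tag{3.4}$$

*Step 1: every configuration has the form (3.3).* Let $(q,E,L)\in\mathfrak M$, and define $\kappa_a$ by (3.4). Suppose $h\in\mathcal D_q$ vanishes at $a$. Applying (2.3) to $f=h/(x-a)$ and $g=\delta_a$ gives $\langle Lh,\delta_a\rangle=i\langle f,u\rangle$. Hence $\langle Lh,\delta_a\rangle=\ell_a(h)$ on all of $\mathcal D_q$.

By Lemma 2.4 there is a unique $e\in R(i)\mathbb C^E$ with $Pe=\delta_a$. It satisfies $\langle(L+i)h,e\rangle=0$ for $h\in\mathcal D_q$. This says that $Qe=w_a$, so $e=e_a$. Since $Q(L-i)e_a=0$, we obtain (3.3), and the domain is the stated one.

*Step 2: an equation for $w_a$.* Put $B_0=1-uu^*$. Let $g\in\operatorname{dom}x$ and $f=(L_q+i)^{-1}g$. By Lemma 2.1(d),
$$(x-a)f=(L_q+i)^{-1}\big((x-a)g-iB_0f\big).$$
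Applying $\ell_a$ gives $i\langle f,u\rangle=-\langle(x-a)g-iB_0f,w_a\rangle$. As $g$ is arbitrary, $h_a:=(x-a)w_a$ belongs to $\mathcal D_q$, and
$$(L_q-i)h_a=-i(B_0w_a-u)=-iQBe_a.\tag{3.5}$$

*Step 3: the commutation relation.* Let $L$ be given by (3.3). Since $(X-a)e_a=h_a$, we have
$$(X-z)^{-1}e_a=\frac{e_a-(x-z)^{-1}h_a}{a-z}.$$
So the resolvents of $X$ preserve $\operatorname{dom}L$.

Let $\omega(f,g)$ be the left side of (1.1) minus the right side. This is a skew-Hermitian form, and it vanishes on $\mathcal D_q\cap\operatorname{dom}x$ by Lemma 3.1. For $h$ in that space, (3.5) gives
$$\omega(h,e_a)=\langle h,(L_q-i)h_a+iQBe_a\rangle=0.$$
Finally,
$$\omega(e_a,e_c)=(c-a)\rho_{ac}+iN_{ac},\qquad N_{ac}=\langle w_a,h_c\rangle+\langle h_a,w_c\rangle-\langle Be_a,e_c\rangle.$$
The matrix $N$ is Hermitian. We show that its diagonal vanishes. Put $\zeta=\langle w_a,u\rangle$. Identity (2.3) for $L_q$, with $f=g=w_a$, reads
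$$-2\operatorname{Im}\langle L_qh_a,w_a\rangle=\|w_a\|^2-|\zeta|^2.$$
Inserting (3.5) gives
$$2\langle h_a,w_a\rangle=\|w_a\|^2+1-|1+\zeta|^2=\langle Be_a,e_a\rangle,$$
that is, $N_{aa}=0$.

Therefore (3.3) is a configuration exactly when $\rho_{ac}=iN_{ac}/(a-c)$ for $a\neq c$. The numbers $\kappa_a\in\mathbb C$ and $\rho_a\in\mathbb R$ are free. ∎

We record that changing each $\rho_a$ to $\rho_a+c_a$, with $\kappa$ fixed, adds $\sum_ac_a\delta_a\delta_a^*$ to $L$. If $q=0$ and $\kappa=0$, then $L$ is the direct sum of $D$ and Moser's Lax matrix.

## 4. Proof of Theorem A(2) and (3)

We use two facts from trace-class scattering theory. Let $H_0$ be self-adjoint in a subspace $\mathcal H_0\subset\mathcal H$ of finite codimension, and let $H$ be self-adjoint in $\mathcal H$. Put $\Delta(H)=(H-i)^{-1}|_{\mathcal H_0}-(H_0-i)^{-1}$.

**(T1)** If $\Delta(H)$ is trace class, the wave operators $W^\pm(H,H_0)$ exist and are complete. This is the Kuroda–Birman theorem [RS, Theorem XI.9].

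**(T2)** If $\|\Delta(H_n)\|_1\to0$, then $W^\pm(H_n,H_0)\to P_{ac}(H_0)$ strongly.

For (T2), put $\mathcal I_n=(H_n-i)^{-1}(H_0-i)^{-1}$, so that $H_n\mathcal I_n-\mathcal I_nH_0=-\Delta(H_n)$. For $f$ with bounded $H_0$-spectral density, Pearson's estimate [RS, Theorem XI.7 and its corollary] gives
$$\|(W^\pm(H_n,H_0;\mathcal I_n)-\mathcal I_n)f\|^2\le C_f\|\Delta(H_n)\|_1.$$
The difference $\mathcal I_n-(H_0-i)^{-2}$ is compact and tends to zero in norm. Hence $(W^\pm(H_n,H_0)-1)(H_0-i)^{-2}f\to0$, and (T2) follows by density.

### Part (2)

Let $\mathbf q=(q,E,L)$, and drop the subscript $\mathbf q$. Lemmas 2.2(b) and 2.5, applied to the dual triple, give the assertions on the singular spectrum of $L$.

By Lemmas 2.4 and 3.1, $T=(D-i)^{-1}\oplus0$. By (2.4) and (T1), the operators $W^\pm$ exist and are complete. So $\Phi$ is unitary. It carries $(L,-X,v)$ to $(\lambda,M,b/\sqrt{2\pi}+\sum_{\lambda\in\Lambda}\delta_\lambda)$, which is therefore a triple. The mass identity follows.

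It remains to identify the compression of $M$. The limit operator of the dual triple is
$$T'=\lim_{t\to+\infty}e^{itL}(t-X-i)^{-1}e^{-itL}.$$
Since $(t-x-i)^{-1}e^{-itD}=e^{-itD}(-x-i)^{-1}$, we get $T'W^+=W^+(-x-i)^{-1}$. Also $\mathcal F(-x)\mathcal F^{-1}=D$. So $V=W^+\mathcal F^{-1}$ satisfies the hypotheses of Proposition 3.2 for the dual triple. Hence the compression of $M$ is $L_b$. ∎

### Part (3)

Conjugating the definition of $W^+$ gives $e^{isX}W^+e^{-isx}=W^+(L_s,D)$. By (2.4) and (T2),
$$\lim_{s\to+\infty}e^{isX}W^+e^{-isx}f=f\qquad(f\in L^2).\tag{4.1}$$
Applying $\Phi$ yields
$$\Phi f=\lim_{s\to+\infty}e^{-isM}e^{isD}\hat f=W^-_{\mathbf b}\hat f.$$
Pairing with $\Phi v=v_{\mathbf b}$ proves the formula for $\hat q$ in (1.2). The formula for $E$ holds because $M$ is unitarily equivalent to $-X$.

Put $\mathbf q'=\mathcal J\mathcal S\mathbf q$ and $\mathbf q''=\mathcal J\mathcal S\mathbf q'$. We show that $\mathbf q''=\mathbf q$. The antiunitary map $A=J\Phi_{\mathbf q}$ satisfies
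$$AXA^{-1}=-L',\qquad ALA^{-1}=-X',\qquad Av=v'.$$
Let $A'=J\Phi_{\mathbf q'}$. The unitary map $U=A'A$ carries $(X,L,v)$ to $(X'',L'',v'')$. Thus $E''=E$. Since $\delta_a=1_{\{a\}}(X)v$, we also have $U\delta_a=\delta_a$.

Put $Kf=\mathcal F^{-1}Jf=\mathcal F\bar f$. Then $Ke^{-isD}K=e^{-isx}$, and $A^{-1}=W^+K$ on $L^2$. Antilinearity gives $A^{-1}e^{isL'}=e^{isX}A^{-1}$. Therefore, for $f\in L^2$,
$$U^{-1}f=A^{-1}W^+_{\mathbf q'}Kf=\lim_{s\to+\infty}A^{-1}e^{isL'}e^{-isD}Kf=\lim_{s\to+\infty}e^{isX}W^+e^{-isx}f=f,$$
by (4.1). So $U=1$ and $(\mathcal J\mathcal S)^2=\mathrm{id}$. ∎

## 5. Proof of Theorem B

**(1)** This is immediate from Theorem A(3).

**(2)** Lemma 2.2(b),(c) for the dual triple, together with Lemma 3.1(b), shows that $\mathcal U$ is open and contains the ball.

If $q\in\mathcal U$, then $\Lambda=\emptyset$ and $L_b$ is unitarily equivalent to $-x$. So $b\in\mathcal U$ and $\|b\|_2=\|q\|_2$. As $\mathcal J$ preserves $\mathcal U$, the map $\mathcal S$ is a bijection of $\mathcal U$.

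By Lemma 3.1(b), (T2) and the chain rule for wave operators,
$$q\mapsto W_q^\pm\quad\text{is strongly continuous on }L^2.\tag{5.1}$$
On $\mathcal U$ these operators are unitary, so their adjoints are strongly continuous too. Thus $\mathcal S$ and $\mathcal S^{-1}=\mathcal J\mathcal S\mathcal J$ are continuous on $\mathcal U$.

**(3)** Let $q\in L^2_+$, $h\in C_c^\infty(-\infty,0)$ and $f=\mathcal F^{-1}h$. Then $C_+(\bar qe^{-itD}f)=0$ for all $t$, so $e^{-itL_q}f=e^{-itD}f$ and $\Phi f=h$. Consequently $\langle b,h\rangle=\langle q,f\rangle=0$ and $Mh=-\Phi(xf)=Dh$.

Conversely, assume the two conditions. The space $C_c^\infty(-\infty,0)$ is invariant under $e^{isD}$ for $s\ge0$. For $h$ in this space we therefore have $e^{-isM}e^{isD}h=h$ for $s\geq 0$, and so $W^-_{\mathbf b}h=h$. By (1.2), $\langle\hat q,h\rangle=\langle b,h\rangle=0$. Thus $q\in L^2_+$.

If $b=0$ on $(-\infty,0)$, then (3.2) shows that the second condition is equivalent to
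$$\kappa_\lambda=\frac i{\sqrt{2\pi}}\int_0^\infty\frac{\chi_\lambda(\mu)\overline{b(\mu)}}{\mu-\lambda}\,d\mu\qquad(\lambda\in\Lambda,\ \lambda<0).$$

We now identify $\beta$. For $q\in L^2_+$, the first paragraph shows that $L^2_+$ reduces $L_q$. The part of $L_q$ in $L^2_+$ is the operator of [FR]. By [FR, Theorem 5.3], the transform
$$\Phi_{FR}f(\lambda)=\frac1{\sqrt{2\pi}}\int f(x)\overline{m_e(x,\lambda-0i)}\,dx$$
extends to a partial isometry that diagonalizes its absolutely continuous part and annihilates its eigenfunctions. For almost every $\lambda>0$, the function $m_e(\cdot,\lambda-0i)$ is bounded, and $m_e-e^{i\lambda x}\to0$ as $x\to+\infty$. Moreover $\beta=\sqrt{2\pi}\,i\,\Phi_{FR}q$.

For $f\in L^1\cap L^2_+$, the functions $e^{it\lambda}\Phi_{FR}[f(\cdot-t)]$ converge in $L^2$ to $\Phi_{FR}W^+f$ as $t\to+\infty$. By dominated convergence they converge almost everywhere to $\hat f$. Hence $\Phi_{FR}=\mathcal F(W^+)^*$ on $L^2_+$, and $\beta=\sqrt{2\pi}\,i\,b$.

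**(4)** Let $q\in L^1\cap L^2_+$. Let $\lambda$ be an eigenvalue, with Frank–Read constant $\gamma$, and let $\varphi=\varphi_\lambda$. By [FR, Lemma 3.2, Theorem 8.1, Lemma 8.5], we have $\varphi\in L^1$, $x\varphi\in L^\infty$, and
$$(L_q-k)^{-1}v=\frac\varphi{\lambda-k}-i(\gamma+x)\varphi+o(1)\tag{5.2}$$
weak-$*$ in $L^\infty$ as $k=\lambda+i\varepsilon\to\lambda$. This expansion is the definition of $\gamma$; the eigenfunction used in [FR] is $-i\sqrt{2\pi}\varphi$.

The function $f=\Phi^*\chi_\lambda$ lies in $\operatorname{dom}x\subset L^1$ and is orthogonal to $\varphi$. Testing (5.2) against it gives
$$\kappa_\lambda=-\langle xf,\varphi\rangle=\frac i{\sqrt{2\pi}}\lim_{\varepsilon\downarrow0}\int\frac{\chi_\lambda(\mu)\overline{b(\mu)}}{\mu-\lambda+i\varepsilon}\,d\mu.$$
So $\kappa_\lambda$ is determined by $b$ and $\lambda$. Testing (5.2) against $\varphi$ gives $\gamma=-\int x|\varphi|^2dx$, and hence
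$$\langle e^{isM}\delta_\lambda,\delta_\lambda\rangle=\int e^{-isx}|\varphi|^2dx=1+is\gamma+o(s).$$

Suppose $\tilde q\in L^1\cap L^2_+$ has the same Frank–Read data. Then it has the same $b$, $\Lambda$ and $\kappa_\lambda$. By Section 3, $\tilde M=M+\sum_\lambda c_\lambda\delta_\lambda\delta_\lambda^*$ for some real $c_\lambda$. Duhamel's formula gives
$$\langle(e^{is\tilde M}-e^{isM})\delta_\lambda,\delta_\lambda\rangle=isc_\lambda+o(s).$$
Equality of the constants $\gamma$ forces $c_\lambda=0$. Thus $\mathcal S\tilde q=\mathcal Sq$, and $\tilde q=q$. ∎

## 6. Proof of Theorem C

### The group, and part (3)

By Lemma 2.2(d) and duality, $(\lambda,\overline{M-2t\lambda},v_{\mathbf b})$ is a triple. The compression of $\overline{M-2t\lambda}$ is self-adjoint and extends the essentially self-adjoint operator $L_b-2t\lambda$ on $\mathcal D_b\cap\operatorname{dom}\lambda$. A direct computation on this core gives
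$$e^{-it\lambda^2}\,\overline{(L_b-2t\lambda)}\,e^{it\lambda^2}=L_{e^{-it\lambda^2}b}.\tag{6.1}$$
So $\mathcal E_t$ maps $\mathfrak M$ to itself. The group law holds on the cores, and hence for the closures.

Let $q\in L^2$, $v=q/\sqrt{2\pi}$ and $X_t=\overline{x+2tL_q}$. By construction, the unitary map
$$V_{t,q}=\Phi_{\Psi_tq}^*Z_t\Phi_q$$
carries $(X_t,L_q,v)$ to the triple of $\Psi_tq$, and
$$V_{t,q}W^+_q=W^+_{\Psi_tq}\,e^{-itD^2}.\tag{6.2}$$
This gives the description of $\Omega$. It also shows that if $\Psi_tq=(q_*,E,L)$, then the spectral measure of $q$ for $X_t$ is $|q_*|^2dx+2\pi\sum_{a\in E}\delta(x-a)$.

Let $(t_n,q_n)\to(t,q)$, and put $X_n=\overline{x+2t_nL_{q_n}}$ and $v_n=q_n/\sqrt{2\pi}$. For $g\in\operatorname{dom}x$ let $f_n=(L_{q_n}-i)^{-1}g$ and $f=(L_q-i)^{-1}g$. Lemmas 2.1(d) and 3.1(b) give $f_n\to f$ and $X_nf_n\to X_tf$. Such $f$ form a core for $X_t$, so $X_n\to X_t$ in the strong resolvent sense. This proves part (3). By Lemma 2.2(c), it also proves that $\Omega$ is open.

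### Continuity

Suppose in addition that $(t_n,q_n)$ and $(t,q)$ lie in $\Omega$. Write $V_n=V_{t_n,q_n}$ and $V=V_{t,q}$.

For fixed $s$, the operators $e^{isX_n}(L_{q_n}+s-i)^{-1}e^{-isX_n}$ converge strongly, and the right side of (2.4) converges as well. Hence $T(X_n,L_{q_n},v_n)\to T(X_t,L_q,v)$ strongly. By Lemma 3.1(c), this means that $V_n^*DV_n\to V^*DV$ in the strong resolvent sense. We already know that $V_n^*xV_n\to V^*xV$ in that sense.

So $Y_n=V_nV^*$ satisfies $Y_n^*\mathcal WY_n\to\mathcal W$ strongly for every Weyl operator $\mathcal W=e^{i(sx+aD)}$. We use von Neumann's formula
$$g_0g_0^*=\frac1{2\pi}\iint e^{-(s^2+a^2)/4}e^{i(sx+aD)}\,ds\,da,\qquad g_0=\pi^{-1/4}e^{-x^2/2}.$$
It gives $|\langle Y_ng_0,g_0\rangle|\to1$. Choose unimodular $\omega_n$ with $\omega_nY_ng_0\to g_0$. Then $\omega_nY_n\mathcal Wg_0\to\mathcal Wg_0$ for every $\mathcal W$. These vectors span a dense subspace, so $\omega_nV_n\to V$ strongly. In particular,
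$$\omega_n\Psi_{t_n}q_n=\omega_nV_nq_n\to\Psi_tq.$$

The operator $W_q^+$ does not change when $q$ is multiplied by a constant phase. Hence $W^+_{\Psi_{t_n}q_n}\to W^+_{\Psi_tq}$ by (5.1). Multiplying (6.2) for $(t_n,q_n)$ by $\omega_n$ and passing to the limit shows that $\omega_n\to1$. This completes part (1).

### Part (2)

By the local theory in $H^s(\mathbb R)$ [MP, CFL], data in $H^\infty$ have a unique maximal solution $q\in C(I;H^\infty)$. It extends past any finite time up to which all its Sobolev norms stay bounded.

The equation reads $q_t=\mathcal Pq$, with $\mathcal P=i\partial^2+2q\partial C_+\bar q$. We check the Lax equation of [GL, KLV] on all of $L^2$. With $g=\partial_x|q|^2$, the Leibniz rule gives
$$[\mathcal P,L_q]=-iq''C_+\bar q+iqC_+\bar q''-2qC_+gC_+\bar q.$$
Since $g$ is real, $C_+gC_+=g_+C_++C_+\overline{g_+}$, where $g_+=C_+g$. Therefore
$$[\mathcal P,L_q]=-q_tC_+\bar q-qC_+\bar q_t=\partial_tL_q.$$

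The operators $\mathcal P(t)$ are skew-adjoint on the fixed domain $H^2$ and depend smoothly on $t$. By Kato's theorem [RS, Theorem X.70], they generate a unitary propagator $U(t)$ that preserves $H^2$. It satisfies
$$U(t)q_0=q(t),\qquad U(t)^*L_{q(t)}U(t)=L_{q_0}.\tag{6.3}$$

Next, writing $D_+=DC_+$, put
$$A_s=e^{-isx}\mathcal Pe^{isx}-\mathcal P=-i(2sD+s^2)+2iq\big((D+s)_+-D_+\big)\bar q.$$
As $s\to0$, $A_s/(is)\to-2L_q$ strongly and boundedly from $H^1$ to $L^2$. For $f\in H^2\cap\operatorname{dom}x$,
$$U(t)^*e^{isx}U(t)f-e^{isx}f=-\int_0^tU(t')^*e^{isx}A_s(t')U(t')f\,dt'.$$
Divide by $is$ and let $s\to0$. Since these $f$ form a core, we obtain
$$U(t)^*xU(t)=\overline{x+2tL_{q_0}}.\tag{6.4}$$

Finally, Duhamel's formula gives
$$\|(U(t)-e^{-itD^2})f\|\le2\Big|\int_0^t\|q\,\partial C_+(\bar q\,e^{-it'D^2}f)\|\,dt'\Big|.\tag{6.5}$$
If $f$ is a Schwartz function translated by $a$, the right side tends to $0$ as $a\to\infty$. Together with (6.3) this gives $U(t)W^+_{q_0}=W^+_{q(t)}e^{-itD^2}$.

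By (6.3), $U(t)$ also maps the eigenvectors $\varphi_\lambda$ of $L_{q_0}$ to those of $L_{q(t)}$. Thus $\Phi_{q(t)}U(t)=Z_t\Phi_{q_0}$. With (6.3) and (6.4), this says that $\mathcal Sq(t)=\mathcal E_t\mathcal Sq_0$. Therefore
$$q(t)=\Psi_tq_0,\qquad U(t)=V_{t,q_0},\qquad I\subset I(q_0).$$

Suppose an endpoint $t_*$ of $I$ belongs to $I(q_0)$. By part (1), the orbit up to time $t_*$ is precompact in $L^2$. A frequency splitting and the Gagliardo–Nirenberg inequality then give, uniformly on this orbit,
$$\|qC_+|q|^2\|_2\le C\|q\|_6^3\le\tfrac12\|q'\|_2+C'.$$
By (6.3), every $\|L_q^nq\|_2$ is conserved. The case $n=1$ now bounds the $H^1$ norm. For $n\ge1$,
$$D^{n+1}q=L_q^{n+1}q+\sum_{j=0}^nD^jqC_+\bar q\,L_q^{n-j}q,$$
and the $L^2$ norm of the sum is controlled by $\|q\|_{H^n}$. So all Sobolev norms stay bounded, which contradicts maximality. Hence $I=I(q_0)$.

### Part (4)

The first assertion follows from Lemma 2.2(b).

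Let $q_0\in\mathcal U$, $b=\mathcal Sq_0$, $b_t=e^{-it\lambda^2}b$ and $\tau=-1/(4t)$. Take $t>0$ so large that $\tau\in I(b)$. Then
$$\overline{L_b-2t\lambda}=-2t\,\overline{(\lambda+2\tau L_b)}$$
has no eigenvalue. By (6.1) and Theorem B(1), $q(t):=\Psi_tq_0$ lies in $L^2$. By (1.2) and (6.1),
$$e^{it\lambda^2}\hat q(t)=\Theta^*b,\qquad\Theta:=e^{it\lambda^2}W^-_{b_t}e^{-it\lambda^2}=\lim_{s\to+\infty}e^{is\overline{(\lambda+2\tau L_b)}}\,e^{-is\overline{(\lambda+2\tau D)}}.$$

We claim that $\Theta=V_{\tau,b}^*e^{-i\tau D^2}$. For fixed $\tau$, both sides are strongly continuous in $b$ on the open set where $\tau\in I(b)$. This follows from (5.1) and the continuity proof above. So we may assume $b\in H^\infty$.

Let $U=V_{\tau,b}$ be the propagator for the smooth solution with initial datum $b$. By (6.4),
$$\Theta=\lim_{s\to+\infty}U^*e^{is\lambda}\,(Ue^{i\tau D^2})\,e^{-is\lambda}e^{-i\tau D^2}.$$
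If $\hat g\in C_c^\infty(-A,A)$, then $f=e^{i\tau D^2}e^{-is\lambda}g$ has frequencies below $A-s$. For this $f$ and $s>A$, the integrand in (6.5) is at most
$$C\,\|\Psi_{t'}b\|_\infty\,\|\hat g\|_{L^1}\,\big\|1_{\{|D|>s-A\}}D\Psi_{t'}b\big\|_2.$$
This tends to $0$ as $s\to+\infty$, uniformly for $t'\in[\tau,0]$. Hence $(Ue^{i\tau D^2}-1)e^{-is\lambda}\to0$ strongly, and the claim follows.

We have obtained the exact formula
$$\mathcal F\big(e^{itD^2}\Psi_tq_0\big)=e^{i\tau D^2}\Psi_\tau(\mathcal Sq_0),\qquad\tau=-\frac1{4t}.$$
By part (1), the right side tends to $\mathcal Sq_0$ in $L^2$ as $t\to+\infty$. ∎
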